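\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4,enumitem}
\setenumerate[1]{label=(\roman*)}

\newcommand{\nCSP}{\textsf{\#CSP}}
\newcommand{\nSAT}{\textsf{\#SAT}}
\newcommand{\nBIS}{\textsf{\#BIS}}
\newcommand{\nP}{\textsf{\#P}}
\newcommand{\FP}{\textsf{FP}}
\newcommand{\NP}{\textsf{NP}}
\newcommand{\RP}{\textsf{RP}}
\newcommand{\eqAP}{=_{\mathrm{AP}}}
\newcommand{\leAP}{\leq_{\mathrm{AP}}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\val}{\operatorname{val}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}

\title{The approximability of weighted Boolean \nCSP\\ is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that there is no effective classification of the complexity of
approximating the partition function of a nonnegatively weighted Boolean
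CSP. From any Turing machine we compute a single, strictly positive
constraint function. If the machine runs forever, then the partition
function has a deterministic fully polynomial approximation scheme on all
instances, with no restriction on degrees. If the machine halts, then
approximating it within an exponential factor is NP-hard. Both conclusions
persist throughout a neighbourhood of the function. Hence, unless NP=RP, no
algorithm can tell which weighted Boolean CSPs have a \emph{fully polynomial
randomised approximation scheme}, even if it is only required to answer on a
dense set of functions. In contrast, effective classifications are known for
exact evaluation, for unweighted constraints, and for languages with free
unary weights.
\end{abstract}

\section{Introduction}

This paper gives a negative answer to the problem of effectively classifying
weighted Boolean counting CSPs by the complexity of approximation. Each such
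problem is specified by a finite set $\Gamma$ of nonnegative functions of
Boolean variables. An instance applies these functions to tuples of
variables, and $\nCSP(\Gamma)$ asks for the sum, over all assignments, of the
product of the resulting values.

For \emph{exact} evaluation the picture is complete. Creignou and
Hermann~\cite{CH} proved a dichotomy for Boolean relations, and Dyer,
Goldberg and Jerrum~\cite{DGJ09} extended it to nonnegative weights.
Dichotomies with decidable criteria are now known on every finite
domain~\cite{DR,CCL}.

For \emph{approximation}, Dyer, Goldberg and Jerrum~\cite{DGJ10} classified
Boolean relations. Bulatov, Dyer, Goldberg, Jerrum and
McQuillan~\cite{BDGJM} treated weighted languages that are
\emph{conservative}, meaning that all unary weights are available. The
general weighted Boolean case has remained open; see the discussions
in~\cite{Chen,Backens}.

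Our main theorem (Theorem~\ref{thm:main}) shows that, without the assumption
on unary weights, telling the easy languages from the hard ones is at least
as difficult as the halting problem. The easy languages in the construction
have deterministic approximation schemes and the hard ones are \NP-hard to
approximate. So the conclusion does not depend on the status of any problem
of intermediate complexity.

It is worth noting that the difficulty is not confined to borderline cases.
For symmetric antiferromagnetic functions of two variables, the results
of~\cite{LLY,SS} give a classification away from a threshold defined by
uniqueness on trees. One might hope for a similar theorem at higher arity,
with a computable threshold on which the answer is left open. Our result
excludes this too.

\subsection{Weighted constraint satisfaction}

Let $F\colon\{0,1\}^k\to\mathbb{Q}_{\ge0}$. An \emph{instance} $I$ of
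$\nCSP(F)$ consists of a set $V$ of variables and a list of \emph{scopes}
$\mathbf{v}_1,\dots,\mathbf{v}_m\in V^k$, one for each \emph{constraint}.
Scopes may be repeated, and so may variables within a scope. The
\emph{partition function} is
\[
 Z_F(I)=\sum_{\sigma\colon V\to\{0,1\}}\ \prod_{i=1}^m F(\sigma(\mathbf{v}_i)).
\]
In $\nCSP(\Gamma)$, each constraint may use any function from~$\Gamma$. The
\emph{degree} of a variable is its number of occurrences. Relations are
identified with their indicator functions.

\subsection{Approximation and the known classifications}

An \emph{FPTAS} for $\nCSP(F)$ is a deterministic algorithm that takes $I$
and $\varepsilon>0$, and finds $Z_F(I)$ within a factor $\exp(\varepsilon)$
in time polynomial in $|I|$ and $1/\varepsilon$. An \emph{FPRAS} is a
randomised algorithm that does the same with probability at least~$3/4$. We
write $\leAP$ for the approximation-preserving reducibility of Dyer,
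Goldberg, Greenhill and Jerrum~\cite{DGGJ}, and $\eqAP$ for reducibility in
both directions. The usual benchmarks are \nSAT, which counts the models of a
CNF formula, and \nBIS, which counts the independent sets of a bipartite
graph. The former has no FPRAS unless $\NP=\RP$.

The two classifications closest to this paper are as follows.

\begin{theorem}[Dyer, Goldberg and Jerrum~\cite{DGJ10}]
Let $\Gamma$ be a finite set of Boolean relations. If all are affine, then
$\nCSP(\Gamma)\in\FP$. Failing that, if all are conjunctions of implications
and unary relations, then $\nCSP(\Gamma)\eqAP\nBIS$. In the remaining case
$\nCSP(\Gamma)\eqAP\nSAT$.
\end{theorem}

A function is of \emph{product type} if it is a product of unary functions,
equalities and disequalities. It is \emph{log-supermodular} if
$F(x\vee y)F(x\wedge y)\ge F(x)F(y)$ for all $x,y$.

\begin{theorem}[Backens et al.~\cite{Backens}, extending~\cite{BDGJM}]
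\label{thm:updown}
Let $\Gamma$ be a finite set of nonnegative rational functions that contains
two positive unary functions, one strictly increasing and one strictly
decreasing. If all members of $\Gamma$ are of product type, then
$\nCSP(\Gamma)\in\FP$. Failing that, if all are log-supermodular, then
$\nBIS\leAP\nCSP(\Gamma)$. In the remaining case there is no FPRAS unless
$\NP=\RP$.
\end{theorem}

In both theorems the case that applies can be read off from the tables of the
functions. Undecidability of a counting classification has recently been
reported in a different setting, namely exact evaluation on planar
instances~\cite{planar}.

\subsection{Notation for fields}

A \emph{field} is a vector $h\in[0,1]^V$. We define $Z_F(I;h)$ by giving the
assignment $\sigma$ the extra weight $\prod_v h_v^{\sigma(v)}$, where
$0^0=1$. A variable with $h_v=0$ is \emph{pinned}. A \emph{ground function}
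is one of the form $\prod_i a_i^{x_i}$ with every $a_i\in\{0,\frac12\}$. We
write $F^{\otimes R}(x^1,\dots,x^R)=F(x^1)\cdots F(x^R)$.

\subsection{The result}

\begin{theorem}\label{thm:main}
There is an algorithm that takes a Turing machine $M$ and outputs a function
$F_M\colon\{0,1\}^N\to\mathbb{Z}_{>0}$, for some $N$, such that the following
holds for every rational function $F$ with $\|F-F_M\|_\infty<1$.
\begin{enumerate}
\item If $M$ does not halt, then $\nCSP(F)$ has an FPTAS.
\item If $M$ halts, then for some $c>1$ it is \NP-hard to approximate
$Z_F(I)$ within a factor $c^{|V|}$, and $\nCSP(F)\eqAP\nSAT$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
Suppose $\NP\ne\RP$. Then it is undecidable whether $\nCSP(F)$ has an FPRAS.
Moreover, an algorithm for this question that never gives a wrong answer must
fail to terminate on every rational point of some nonempty open set of
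positive functions.
\end{corollary}

The arity $N$ depends on~$M$. The theorem does not rule out a classification
whose criterion cannot be checked.

The function $F_M$ is essentially a sum of two terms, a ground function and a
competitor. The competitor outweighs the ground function on some instance
exactly when $M$ halts. It then supplies an increasing unary function, as in
Theorem~\ref{thm:updown}. Encoding halting as a contest between two phases is
an idea familiar from the undecidability of the spectral gap~\cite{CPW}. The
obstacle here is that we have no control over the instance. Boolean variables
carry no types, any arguments may be identified, and degrees are unbounded.

The proof has four ingredients:
(1)~the undecidability, with a gap, of subgroup tests, due to Bowen, Chapman,
Lubotzky and Vidick~\cite{BCLV,BCV} (Section~\ref{sec:tests});
(2)~inequalities that penalise the competitor for every place where an
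instance fails to describe a group action (Sections~\ref{sec:links}
and~\ref{sec:ports});
(3)~an exact expansion that turns the value of a test into a ratio of
partition functions (Section~\ref{sec:run}); and
(4)~the algorithms for polymer models of~\cite{HPR,JKP}
(Section~\ref{sec:polymer}).

\section{The parts of the construction}

\subsection{Two observations}

Partition functions are affine in each coordinate of the field, which gives
the following.

\begin{observation}\label{obs:pin}
If $Z_B(I;h)\le c\,Z_A(I;h)$ for every $h\in\{0,1\}^V$, then the same is true
for every field.
\end{observation}

When all constraints are ground functions, the partition function has the
form $\prod_v(1+\mu_v)$ with $0\le\mu_v\le1$. Each factor lies between $1$
and~$2$, so we also have the following.

\begin{observation}\label{obs:drop}
If all constraints are ground functions, then deleting $j$ of their unary
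factors multiplies the partition function by at most $2^j$, whatever the
field.
\end{observation}

\subsection{Subgroup tests}\label{sec:tests}

A \emph{test} consists of a finite set $S$ of generators, a finite set $K$ of
nontrivial reduced words in the free group on~$S$, and a function
$\tau\colon2^K\to[0,1]\cap\mathbb{Q}$. An \emph{action} on a finite nonempty
set $X$ assigns a permutation $x\mapsto x\cdot s$ of $X$ to each $s\in S$.
Its \emph{value} is
\[
 \val(X)=\frac1{|X|}\sum_{x\in X}\tau\bigl(\{w\in K: x\cdot w=x\}\bigr).
\]
In~\cite{BCLV} a test is a distribution over finitely many Boolean
challenges. Averaging the challenges gives the form above, and the supremum
of $\val(X)$ is what is there called the sofic value. The next theorem rests
on a strengthening of $\textsf{MIP}^*=\textsf{RE}$~\cite{MIP}.

\begin{theorem}[{\cite[Section 7]{BCLV}, using \cite{BCV}}]\label{thm:tests}
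There is an algorithm that takes a Turing machine $M$ and outputs a test and
a rational $\lambda\in(0,1)$ with the following properties. If $M$ halts,
then the supremum of $\val(X)$ over finite actions is~$1$. If $M$ does not
halt, then $\val(X)\le1-\lambda$ for every finite action.
\end{theorem}

Fix $M$, its test, and~$\lambda$. Every constant chosen in this section can
be computed from these data. We may assume $S\subseteq K$, by adding words
that $\tau$ ignores. M\"obius inversion gives rationals $c_J$, for
$J\subseteq K$, such that $\tau(L)=\sum_{J\subseteq L}c_J$. Let
$\operatorname{fix}(J)$ be the number of points fixed by every word of~$J$.
Then
\begin{equation}\label{eq:mobius}
 |X|\,(\val(X)-c_\emptyset)=\sum_{J\ne\emptyset}c_J\operatorname{fix}(J).
\end{equation}

For each nonempty $J\subseteq K$ we build a directed graph $H_J$ with edges
labelled by~$S$. It has a root $\omega_J$. For each word
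$s_1^{\pm1}\cdots s_\ell^{\pm1}$ in $J$ it has a closed path through the
root, made of $\ell$ new edges and $\ell-1$ new vertices. The $i$th edge has
label $s_i$, and points forwards or backwards according to the exponent. Let
$W$ and $E$ be the vertex and edge sets of the disjoint union of the~$H_J$.
Let $E_s$ be the set of edges labelled~$s$, which is nonempty because
$S\subseteq K$.

An action on $X$ defines a \emph{cover}. This is the graph on $X\times W$ in
which $(x,\omega)$ is adjacent to $(x\cdot s,\omega')$ whenever
$\omega\to\omega'$ is an edge labelled~$s$. A connected component $C$ lies
over a single $H_J$, and has the same number $d(C)$ of vertices above each
vertex of~$H_J$. Those above the root form an orbit of the subgroup generated
by~$J$. So there are at most $|X|$ components over $H_J$, and exactly
$\operatorname{fix}(J)$ of them have $d(C)=1$.

\subsection{Links}\label{sec:links}

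For each $e\in E$ choose rationals $0<q_e<p_e\le\frac34$ with
$p_e^2+q_e^2=1$, the $p_e$ being distinct. This is possible because rational
points are dense on the unit circle. A \emph{link} is an ordered pair $(u,v)$
of arguments, called its \emph{tail} and \emph{head}, together with a
\emph{type}, which is $e$ or $\bar e$ for some $e\in E$. Define
\[
 L_e(1,0)=p_e,\quad L_e(0,1)=q_e,\quad L_e(0,0)=L_e(1,1)=0,\qquad
 L_{\bar e}(u,v)=L_e(v,u).
\]
To each type $t$ corresponds the unit vector $(L_t(1,0),L_t(0,1))$, and these
vectors are distinct. Choose a rational $\rho\in[0.95,1)$ such that any two
distinct ones have inner product at most~$\rho^2$.

Let $k=4|E|$, and divide $k$ arguments into links, one of each type. Put
\[
 A=\prod_{\text{links }(u,v)}2^{-u}(1-v),\qquad
 B_1=\prod_{\text{links }(u,v)}L_{\mathrm{type}(u,v)}(u,v).
\]
Note that $A$ is a ground function. A constraint of arity $k$ will be called
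a \emph{cell}.

Until the end of Section~\ref{sec:ports}, $I$ is an arbitrary instance with
$m$ cells and $h\in\{0,1\}^V$. Two links of $I$ are \emph{paired} if they
have types $e$ and $\bar e$ and scopes $(u,v)$ and $(v,u)$, where $u$ and $v$
are distinct unpinned variables that occur nowhere else.

\begin{lemma}\label{lem:links}
If $I$ has $\ell$ unpaired links, then $Z_{B_1}(I;h)\le\rho^\ell Z_A(I;h)$.
Equality holds when $\ell=0$.
\end{lemma}

\begin{proof}
View the links as the arcs of a directed multigraph on~$V$. Both partition
functions factorise over its weakly connected components, and an isolated
vertex contributes equally to each. Consider a component with $n\ge1$ arcs,
and call its two contributions $z_B$ and~$z_A$. We have $z_A\ge1$. Only
proper $2$-colourings contribute to $z_B$, and there are at most two of them.
We claim that $z_B=z_A=1$ if the component consists of two paired links, and
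that $z_B\le\rho^nz_A$ otherwise.

If there is a loop, then $z_B=0$. If there is a pinned vertex, then
$z_B\le(3/4)^n$. If $n\ge3$, then $z_B\le2(3/4)^n\le0.95^n$. Assume that none
of these cases applies.

If $n=1$, then $z_B\le\sqrt2$ and $z_A=3/2$, so $z_B/z_A<0.95$.

If $n=2$, then $z_B$ is an inner product of two unit vectors, so $z_B\le1$. A
vertex that is not a head contributes at least $5/4$ to $z_A$, and then
$z_B/z_A\le0.8<\rho^2$. If every vertex is a head, then the component is a
directed $2$-cycle and $z_A=1$. In this case $z_B=1$ if the types are $e$ and
$\bar e$ for some~$e$, and $z_B\le\rho^2$ otherwise.
\end{proof}

The \emph{bit} of a link is the value of its tail if the type is $e$, and the
value of its head if the type is~$\bar e$. Paired links have the same bit.
Under the probability distribution with weights given by $B_1$, this bit
equals $1$ with probability $p_e^2$, independently of all other components.

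\subsection{Ports}\label{sec:ports}

We next reward instances in which links with the same label stay together.
For $s\in S$, the links of a cell with types $e\in E_s$ form its \emph{port}
$(s,+)$, and those with the corresponding types $\bar e$ form its port
$(s,-)$. The bits of a port make up a vector $\xi\in\{0,1\}^{E_s}$. Two ports
are \emph{joined} if every link of each is paired with a link of the other.
One of them is then an $(s,+)$ port and the other an $(s,-)$ port, possibly
of the same cell.

Let $\chi_e(1)=q_e/p_e$ and $\chi_e(0)=-p_e/q_e$. For the bit of a pair we
have $\Ex\chi_e=0$ and $\Ex\chi_e^2=1$. Define
\[
 U_s(\xi)=1+\beta\prod_{e\in E_s}\chi_e(\xi_e),
\]
where the rational $\beta\in(0,1)$ is small enough that
$\rho\le U_s\le1/\rho$ for all~$s$. Writing $\xi^{s,\pm}$ for the bits of the
ports of a cell, put
\[
 B_2=B_1\prod_{s\in S}\frac{U_s(\xi^{s,+})\,U_s(\xi^{s,-})}{1+\beta^2}.
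\]
Since $1+\beta^4<(1+\beta^2)^2$, we can choose a rational $\rho_2$ with
$(1+\beta^4)^{1/4}(1+\beta^2)^{-1/2}\le\rho_2<1$.

\begin{lemma}\label{lem:ports}
If $I$ has $r$ ports that are not joined, then
$Z_{B_2}(I;h)\le\rho_2^{\,r}Z_A(I;h)$. Equality holds when $r=0$.
\end{lemma}

\begin{proof}
If $Z_{B_1}(I;h)=0$, then $r>0$ by Lemma~\ref{lem:links}, and there is
nothing to prove. Otherwise, take expectations with the weights given
by~$B_1$.

Call a port \emph{clean} if all its links are paired. At most $\ell$ ports
are not clean, and we bound the factor $U_s$ of each of them by $1/\rho$.
Lemma~\ref{lem:links} then gives
\begin{equation}\label{eq:clean}
 Z_{B_2}(I;h)\le(1+\beta^2)^{-|S|m}\,Z_A(I;h)\;
 \Ex\prod_{\text{clean ports}}U_s(\xi),
\end{equation}
with equality if every port is clean.

Make two ports adjacent when they contain links that are paired with each
other. Expand the product in~\eqref{eq:clean} as a sum over sets of clean
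ports. If a set contains one link of a pair but not the other, its term has
mean zero. Otherwise the set is a union of connected components, and its term
has mean $\beta^j$, where $j$ is the size of the set. Thus the expectation is
$\prod_C(1+\beta^{|C|})$, taken over the components $C$ that consist entirely
of clean ports.

Such a component involves a single label~$s$. It has equally many $(s,+)$
and $(s,-)$ ports, because the pairing matches its links of type $e$ with its
links of type~$\bar e$. So it is either two joined ports or has size at
least~$4$. There are $2|S|m$ ports altogether. The expectation is therefore
at most $(1+\beta^2)^{|S|m-r/2}(1+\beta^4)^{r/4}$, with equality when $r=0$.
\end{proof}

The variables of two joined ports occur in no factors of $B_2$ other than
those of these ports and their links. Under the distribution with weights
given by $B_2$, their common bit vector is therefore independent of all other
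variables. Its law is
\begin{equation}\label{eq:nu}
 \nu_s(\xi)=\frac{U_s(\xi)^2}{1+\beta^2}
 \prod_{e\in E_s}p_e^{2\xi_e}q_e^{2(1-\xi_e)},
\end{equation}
which is positive and rational, and does not depend on the instance.

\subsection{Running the test}\label{sec:run}

The next lemma is the core of the construction. Like Lemma~\ref{lem:ports},
it uses an orthogonal expansion in which only closed diagrams survive. This
is the mechanism of high-temperature and loop series (see, for
example,~\cite{CC}).

\begin{lemma}\label{lem:core}
From $M$ one can compute a ground function $A$, a nonnegative rational
function $B$ of the same arity, and a rational $g>1$, with the following
properties.
\begin{enumerate}
\item If $M$ does not halt, then $Z_B(I;h)\le g^{-m}Z_A(I;h)$ for every
instance $I$ with $m$ constraints and every field~$h$.
\item If $M$ halts, then $Z_B(I)\ge g^mZ_A(I)$ for some instance $I$ with
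$m\ge1$ constraints.
\end{enumerate}
\end{lemma}

\begin{proof}
We keep the function $A$ of Section~\ref{sec:links}, and begin by
defining~$B$.

For each $s$, Gram--Schmidt orthogonalisation gives a rational orthogonal
basis $\{f_{s,D}:D\subseteq E_s\}$ of $L^2(\nu_s)$ with $f_{s,\emptyset}=1$.
Apart from this condition the indexing is arbitrary. Put
$f^*_{s,D}=f_{s,D}/\Ex_{\nu_s}[f_{s,D}^2]$. Then $f^*_{s,\emptyset}=1$ and
\begin{equation}\label{eq:orth}
 \Ex_{\nu_s}\bigl[f_{s,D}\,f^*_{s,D'}\bigr]=\mathbf{1}[D=D'].
\end{equation}

Let $\alpha\in(0,1)$ be a small rational, and let $\theta=\alpha^{|W|}$. Give
each non-root vertex $\omega\in W$ the weight $\alpha_\omega=\alpha$. Give
the root $\omega_J$ the weight that makes the product of the weights over
$H_J$ equal to $\theta c_J$. This weight has absolute value at most
$|c_J|\alpha$. For $Y\subseteq W$, let $D_s^+(Y)$ and $D_s^-(Y)$ be the sets
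of edges in $E_s$ that start in $Y$ and that end in~$Y$, respectively. Define
\[
 T=\sum_{Y\subseteq W}\ \prod_{\omega\in Y}\alpha_\omega\
   \prod_{s\in S}f_{s,D_s^+(Y)}(\xi^{s,+})\,f^*_{s,D_s^-(Y)}(\xi^{s,-}),
\]
\[
 \kappa=1-\theta\,(1-\lambda/2-c_\emptyset),\qquad B=\kappa\,T\,B_2 .
\]
Let $c_*=1+\sum_{J\ne\emptyset}|c_J|$ and $T_*=\max(1,\max T)$. As
$\alpha\to0$, we have $\theta\to0$ and $T\to1$ uniformly. So we can find
$\alpha$ with
\begin{equation}\label{eq:alpha}
 T>0,\qquad 16\,\theta c_*^2\le\lambda,\qquad
 \rho_2\,T_*\,(1-\theta c_*)^{-|W|}\le1 .
\end{equation}
Since $c_\emptyset=\tau(\emptyset)\in[0,1]$, we have $|\kappa-1|\le\theta$,
and so $B\ge0$. Set $g=1+\theta\lambda/4$.

Consider an action on a set $X$ of size~$m$. For a component $C$ of its cover
lying over $H_J$, put
$w_C=\prod_{(x,\omega)\in C}\alpha_\omega=(\theta c_J)^{d(C)}$. Thus
$|w_C|\le\theta c_*\le\frac12$. Let
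\[
 \Phi(X)=\kappa^m\prod_C(1+w_C).
\]
By~\eqref{eq:mobius}, the sum of $w_C$ over components with $d(C)=1$ is
$\theta m(\val(X)-c_\emptyset)$. Each of $\sum_{d(C)\ge2}|w_C|$ and
$\sum_Cw_C^2$ is at most $m\theta^2\sum_{J\ne\emptyset}c_J^2$. We apply
$|\ln(1+w)-w|\le w^2$, valid for $|w|\le\frac12$, to every factor
of~$\Phi(X)$. This yields
\begin{equation}\label{eq:phi}
 \bigl|\ln\Phi(X)-\theta m\,(\val(X)-1+\lambda/2)\bigr|
 \le2m\theta^2c_*^2\le\theta m\lambda/8 .
\end{equation}

Now let $I$ be any instance with $m\ge1$ cells, let $h\in\{0,1\}^V$, and
suppose that $r$ ports are not joined. Let $X$ be the set of cells. Put
$x\cdot s=x'$ when port $(s,+)$ of $x$ is joined to port $(s,-)$ of~$x'$. For
each $s$ this is a partial injection of $X$, which we extend arbitrarily to a
permutation. We claim that the resulting action satisfies
\begin{equation}\label{eq:claim}
 Z_B(I;h)\le\Phi(X)\,Z_A(I;h),\qquad\text{with equality if }r=0 .
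\end{equation}

As before, we may assume $Z_{B_2}(I;h)>0$, and we take expectations with the
weights given by~$B_2$. Call a cell \emph{sound} if all its ports are joined.
At most $r$ cells are unsound. Writing $T_x$ for the factor $T$ of cell~$x$,
Lemma~\ref{lem:ports} gives
\begin{equation}\label{eq:sound}
 Z_B(I;h)\le\kappa^m(\rho_2T_*)^r\,Z_A(I;h)\;\Ex\prod_{x\text{ sound}}T_x,
\end{equation}
with equality if $r=0$.

Expand the product by choosing a set $Y_x\subseteq W$ for each sound cell,
and put $Y_x=\emptyset$ for the others. Joined pairs of ports are
independent, with the laws~\eqref{eq:nu}. By~\eqref{eq:orth}, a term has mean
$\prod_x\prod_{\omega\in Y_x}\alpha_\omega$ if
\[
 D_s^+(Y_x)=D_s^-(Y_{x\cdot s})\qquad\text{for all $x$ and $s$},
\]
and mean zero otherwise. (Where $x\cdot s$ was defined by the extension, both
cells are unsound, so the condition holds automatically.) The condition says
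exactly that $\{(x,\omega):\omega\in Y_x\}$ is a union of components of the
cover. Hence the expectation in~\eqref{eq:sound} is the product of $1+w_C$
over the components that avoid the unsound cells.

At most $r|W|$ components are left out of this product, and each has
$1+w_C\ge1-\theta c_*$. So the expectation is at most
$(1-\theta c_*)^{-r|W|}\prod_C(1+w_C)$. The last condition
in~\eqref{eq:alpha} now gives~\eqref{eq:claim}.

Suppose that $M$ does not halt. Then $\val(X)\le1-\lambda$, and
\eqref{eq:phi} gives $\Phi(X)\le\exp(-\theta\lambda m/4)\le g^{-m}$. Part~(i)
follows from~\eqref{eq:claim} and Observation~\ref{obs:pin}, the case $m=0$
being trivial.

Suppose that $M$ halts, and take an action with $\val(X)\ge1-\lambda/8$. Make
one cell for each $x\in X$. For each $x\in X$, $s\in S$ and $e\in E_s$,
introduce new variables $u$ and~$v$. Place link $e$ of cell $x$ on $(u,v)$,
and link $\bar e$ of cell $x\cdot s$ on $(v,u)$. With no variable pinned, all
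ports are joined and the action recovered from the instance is the given one.
By \eqref{eq:claim} and~\eqref{eq:phi},
$Z_B(I)/Z_A(I)=\Phi(X)\ge\exp(\theta\lambda m/4)\ge g^m$.
\end{proof}

\subsection{An algorithmic tool: polymer models}\label{sec:polymer}

A \emph{polymer model} on a graph is a family of connected vertex sets $U$,
called polymers, with weights $w(U)$. Its partition function is the sum of
$\prod_Uw(U)$ over all collections of polymers whose pairwise distances
exceed~$1$. We need a special case of a theorem of Jenssen, Keevash and
Perkins, which builds on the algorithm of Helmuth, Perkins and
Regts~\cite{HPR} and the convergence criterion of Koteck\'y and
Preiss~\cite{KP}.

\begin{lemma}[{from \cite[Theorem 8]{JKP}}]\label{lem:polymer}
Fix $\Delta$, and consider a class of polymer models on graphs of maximum
degree at most~$\Delta$. Suppose that a polymer $U$ can be recognised, and
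its weight computed, in time $\exp(O(|U|))$, and that
\[
 0\le w(U)\le\bigl(\mathrm{e}^3\Delta(\Delta+2)\bigr)^{-|U|}.
\]
Then the partition function has an FPTAS.
\end{lemma}

\begin{proof}
With decay function $|U|$, the cited theorem gives an FPTAS under the stated
computational assumption, provided that every polymer $U$ satisfies
$\sum_{U'}w(U')\,\mathrm{e}^{2|U'|}\le|U|$. Here $U'$ ranges over the
polymers within distance $1$ of~$U$. A vertex lies in at most
$(\mathrm{e}\Delta)^j$ connected sets of size~$j$. So the sum is at most
$(\Delta+1)|U|\sum_{j\ge1}(\Delta+2)^{-j}=|U|$.
\end{proof}

\section{Assembling the parts: the proof of Theorem~\ref{thm:main}}

Take $A$, $B$ and $g$ from Lemma~\ref{lem:core}, and let $k$ be the arity. We
first enlarge the gap by taking $R$ copies. Put
\[
 N=Rk+3,\qquad\Delta=NR,\qquad
 \delta=\max\bigl\{(10g^{-R})^{1/(2k+7)},\,2^{-R/2}\bigr\}.
\]
As $R$ grows, $\delta$ decays exponentially while $\Delta$ is polynomial. So
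we can find $R$ with
\begin{equation}\label{eq:R}
 2\delta<\bigl(\mathrm{e}^3\Delta(\Delta+2)\bigr)^{-1}.
\end{equation}
In particular $\delta<1$ and $g^R>10$. Let $\eta=2^{-N}g^{-R}$. For
$x\in\{0,1\}^{Rk}$ and $z,y,y'\in\{0,1\}$, define
\begin{align*}
 P(x,z,y,y')&=(1-z)(1-y)(1-y')\,A^{\otimes R}(x),\\
 F_0(x,z,y,y')&=P(x,z,y,y')+z(1-y)(1-y')\,B^{\otimes R}(x)
   +\eta\,\mathbf{1}[y\ne y'].
\end{align*}
The function $P$ is a ground function. Let $\zeta=\eta^2/(1+\max F_0)$, and
call a rational function $F$ \emph{admissible} if $F_0<F<F_0+\zeta$ at every
point.

\begin{lemma}\label{lem:easy}
If $M$ does not halt and $F$ is admissible, then $\nCSP(F)$ has an FPTAS.
\end{lemma}

\begin{proof}
Let $Q=F-P$, so that $0\le Q\le B^{\otimes R}(x)+2\eta$. We first show that,
for every instance $I$ with $m$ constraints and every field~$h$,
\begin{equation}\label{eq:Q}
 Z_Q(I;h)\le(10g^{-R})^m\,Z_P(I;h).
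\end{equation}
Replace $Q$ by its upper bound and expand. Consider a term in which $m_1$
constraints use $B^{\otimes R}$ and the other $m_2$ use $2\eta$. It equals
$(2\eta)^{m_2}Z_B(I';h)$, where $I'$ is an instance on the same variables
with $Rm_1$ cells. By Lemma~\ref{lem:core}(i) and Observation~\ref{obs:drop},
\[
 Z_B(I';h)\le g^{-Rm_1}Z_A(I';h)\le g^{-Rm_1}\,2^{3m_1+Nm_2}\,Z_P(I;h).
\]
The terms therefore sum to at most $(8g^{-R}+2^{N+1}\eta)^mZ_P(I;h)$, which
proves~\eqref{eq:Q}.

Next we express $Z_F(I)$ by a polymer model on a graph of bounded degree.
Call a variable \emph{heavy} if its degree exceeds $R$, and \emph{light}
otherwise. Divide the occurrences of a heavy variable of degree $d$ into
$\lceil d/R\rceil\le2d/R$ \emph{blocks}, each of size at most~$R$. The
vertices of the graph are the constraints and the blocks. Two constraints are
adjacent if they share a light variable. A block is adjacent to the
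constraints that contain its occurrences. Finally, the blocks of each heavy
variable are connected in a path. The maximum degree is at most~$\Delta$.

Let $C$ be a set of constraints and $D$ a set of heavy variables. Use $Q$ at
the constraints in $C$ and $P$ at the others. Let $Z(C,D)$ be the total
weight of the assignments in which the heavy variables with value $1$ are
exactly those in~$D$. Then
\[
 Z_F(I)=\sum_{C,D}Z(C,D).
\]
The number $Z_0=Z(\emptyset,\emptyset)$ is positive, and it is easy to
compute because it is a product over the light variables. We identify $(C,D)$
with the vertex set $U$ consisting of $C$ and all blocks of the variables
in~$D$. Put $w(U)=Z(C,D)/Z_0$.

This weight is multiplicative over the connected components of~$U$. To see
this, recall that $P$ is a product of unary factors, each equal to $1$ at
zero. A light variable that does not occur in $C$ contributes equally to
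$Z(C,D)$ and~$Z_0$. A heavy variable outside $D$ is the constant zero. A
light variable that occurs in $C$ does so in just one component. The blocks
of a variable in $D$ lie in the same component as all the constraints of $C$
that contain it. Hence $Z_F(I)/Z_0$ is the partition function of a polymer
model, whose polymers are the connected sets of the form $(C,D)$. To compute
$w(U)$ we sum over the at most $N|C|$ light variables in~$C$, which takes
time $\exp(O(|U|))$.

It remains to bound $w(U)$. Let $j$ be the number of occurrences of variables
of $D$ in constraints outside~$C$. Let $I_C$ be the instance on $V$ that has
only the constraints in~$C$. For light $v$, let $h_v$ be the weight that the
constraints outside $C$ give to the value $1$ at~$v$. Let $h_v=1$ for
$v\in D$, and $h_v=0$ for the other heavy variables. By~\eqref{eq:Q},
\[
 Z(C,D)\le2^{-j}Z_Q(I_C;h)\le2^{-j}(10g^{-R})^{|C|}Z_P(I_C;h)
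 \le2^{|D|-j}(10g^{-R})^{|C|}Z_0 .
\]
The variables of $D$ have total degree at most $N|C|+j$, and $N\le R(k+3)$.
Therefore
\[
 |U|\le|C|+\frac{2(N|C|+j)}{R}\le(2k+7)|C|+\frac{2j}{R}.
\]
By the definition of $\delta$, it follows that
$w(U)\le2^{|D|}\delta^{|U|}\le(2\delta)^{|U|}$. The result now follows
from~\eqref{eq:R} and Lemma~\ref{lem:polymer}.
\end{proof}

For hardness we construct a variable that is biased towards $1$, and amplify
the bias by repetition. This is the pinning device of Dyer, Goldberg and
Jerrum~\cite{DGJ10}. As in~\cite{Backens}, the repeated unary function is
used to offset a bias in the opposite direction.

\begin{lemma}\label{lem:hard}
If $M$ halts and $F$ is admissible, then for some $c>1$ it is \NP-hard to
approximate $Z_F(I)$ within a factor~$c^{|V|}$.
\end{lemma}

\begin{proof}
Let $I$ be the instance of Lemma~\ref{lem:core}(ii), with $m$ cells. Take $R$
disjoint copies of it and one further variable~$z$. For each $i\le m$, apply
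$F$ to the $R$ copies of the $i$th scope, to $z$, and to two new variables.
Summing over all variables except $z$ gives a positive unary function~$\psi$.
We have
\[
 \sum_{y,y'}F(x,1,y,y')\ge B^{\otimes R}(x),\qquad
 \sum_{y,y'}F(x,0,y,y')\le A^{\otimes R}(x)+6\eta .
\]
The first inequality gives $\psi(1)\ge Z_B(I)^R\ge g^{Rm}Z_A(I)^R$. The
second, with Observation~\ref{obs:drop}, gives
$\psi(0)\le(1+6\eta\,2^{Rk})^mZ_A(I)^R\le2^mZ_A(I)^R$. Hence
$\mu=\psi(1)/\psi(0)$ exceeds~$1$.

Next let $G(y,y')=\sum_{x,z}F(x,z,y,y')$, a sum of $n_0=2^{N-2}$ terms. Then
\[
 1\le G(0,0)\le n_0(1+\max F_0),\qquad 0<G(1,1)<n_0\zeta,
\]
and both $G(0,1)$ and $G(1,0)$ lie between $n_0\eta$ and $2n_0\eta<1$. The
choice of $\zeta$ gives $G(0,0)G(1,1)<G(0,1)G(1,0)$. Consequently
\[
 G(y,y')\,G(y',y)=G(0,0)^2\,a^{y+y'}\,b^{yy'}
\]
for rationals $a,b\in(0,1)$.

We reduce from the independence number of cubic graphs, which is \NP-hard to
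estimate within some constant factor greater than~$1$~\cite{AK}. Let
$\Lambda_0>1$ be a large constant. Choose $t$ with $b^{-t}\ge\mu\Lambda_0$,
and then the least $\ell$ for which $\Lambda=a^{3t}\mu^\ell$ is at
least~$\Lambda_0$. Thus $\Lambda_0\le\Lambda\le b^{-t}$.

Take a cubic graph with $n$ vertices and independence number~$\iota$. Place
$t$ copies of the gadget for $G(y,y')G(y',y)$ on each edge, and $\ell$ copies
of the gadget for $\psi$ on each vertex. This gives an instance of $\nCSP(F)$
with $O(n)$ variables. Up to a known factor, its partition function is
\[
 \Sigma=\sum_{Y}\Lambda^{|Y|}\,b^{t\,e(Y)},
\]
where $Y$ ranges over the vertex sets and $e(Y)$ counts the edges inside~$Y$.
Deleting one end of each such edge shows that $|Y|-e(Y)\le\iota$. So every
term is at most $\Lambda^\iota$, and
$\Lambda^\iota\le\Sigma\le2^n\Lambda^\iota$. An estimate of $\Sigma$ within a
factor $2^n$ therefore determines $\iota$ to within $2n/\log_2\Lambda_0$.
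Since $\iota\ge n/4$, this is \NP-hard when $\Lambda_0$ is large enough.
\end{proof}

The main theorem follows from the last two lemmas.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given $M$, compute $F_0$ and~$\zeta$. None of the choices involved requires
knowing whether $M$ halts. Take an integer $L\ge2/\zeta$ such that $LF_0$ is
integer-valued, and output $F_M=LF_0+1$. If $F$ is rational and
$\|F-F_M\|_\infty<1$, then $F/L$ is admissible. Scaling the function changes
the partition function only by the known factor~$L^m$. So
Lemma~\ref{lem:easy} gives part~(i), and Lemma~\ref{lem:hard} gives the
\NP-hardness in part~(ii).

For the equivalence in part~(ii), clear denominators so that $Z_F$ is
in~\nP. Every problem in \nP\ is AP-reducible to \nSAT~\cite{DGGJ}.
Conversely, an approximation oracle for $\nCSP(F)$ decides an \NP-complete
problem with high probability. Since \nSAT\ has an FPRAS relative to an \NP\
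oracle~\cite{VV}, we obtain $\nSAT\leAP\nCSP(F)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Suppose that an algorithm never errs, and terminates on some rational point
of every nonempty open set of positive functions. Given $M$, dovetail its
runs on all rational $F$ with $\|F-F_M\|_\infty<1$. One of the runs
terminates. Since $\NP\ne\RP$, Theorem~\ref{thm:main} shows that it reports
an FPRAS exactly when $M$ does not halt. This would decide the halting
problem.
\end{proof}

\end{document}
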